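\documentclass[11pt]{amsart}
\usepackage{parskip,geometry,amsmath,amssymb,amsthm,stmaryrd,hyperref}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\A{\mathcal{A}}
\newcommand\G{\mathcal{G}}
\newcommand\E{\mathcal{E}}
\newcommand\W{\mathcal{W}}
\newcommand\mm{\mathbf{m}}
\newcommand\vt{\vartheta}
\newcommand\del{\partial}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Tangent Maps of Dirichlet Minimisers]{Uniqueness of Tangent Maps of Arbitrary Multiplicity for Dirichlet Minimisers in Dimension Three}
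\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Dirichlet-minimising $Q$-valued function of three variables has a unique tangent map at every point, for every $Q$ and in every codimension. The tangent map may be branched and may have sheets of any multiplicity. We also prove uniqueness at infinity, and show that the possible frequencies form a locally finite set.

The main step adapts the successively finer blow-ups of \cite{Min}. Separating the sheets one multiplicity at a time, we show that an almost critical trace is well approximated by a function on a cover of the sphere with boundedly many branch points. On such covers we prove a gradient inequality using o-minimality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Almgren's Dirichlet-minimising $Q$-valued functions (\cite{Alm}; see also \cite{DS}) are the linear model for an area-minimising current near a branch point. Their singularities are studied by rescaling. By monotonicity of the frequency function, every sequence of normalised rescalings has a subsequence converging to a homogeneous minimiser, called a \textit{tangent map}. A basic question of the theory is whether this limit depends on the subsequence. It is known that it does not when the domain has dimension two. We settle the question in dimension three.

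Write $\A_Q=\A_Q(\R^m)$ for the space of unordered $Q$-tuples of points of $\R^m$. A \textit{minimiser} is a map in $W^{1,2}_{\rm loc}$, with values in $\A_Q$, which minimises the Dirichlet energy $\Dir$ under compactly supported changes. The integers $Q\geq2$ and $m\geq1$ are arbitrary.

\begin{thmx}\label{thm:A}
Let $u:B^3_1(0)\to\A_Q$ be a minimiser with $u(0)=Q\llbracket0\rrbracket$ and $u\not\equiv Q\llbracket0\rrbracket$. Then there are $\alpha>0$ and a non-zero minimiser $u_0:\R^3\to\A_Q$, homogeneous of degree $\alpha$, such that
$$r^{-\alpha}u(r\,\cdot)\to u_0\qquad\text{locally uniformly as }r\downarrow0.$$
In particular, $u$ has a unique tangent map at $0$.
\end{thmx}

This covers every singular point. Indeed, near any point a minimiser splits according to its distinct values there, and Theorem \ref{thm:A} applies to each piece once its (harmonic) average is subtracted, unless nothing remains.

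\begin{thmx}\label{thm:B}
\textnormal{(i)} For fixed $Q$ and $m$, a bounded interval contains only finitely many degrees of non-zero homogeneous minimisers $\R^3\to\A_Q$.

\textnormal{(ii)} If $u:\R^3\to\A_Q$ is a non-constant minimiser whose frequency at infinity is $\alpha<\infty$, then $r^{-\alpha}u(r\,\cdot)$ converges locally uniformly, as $r\to\infty$, to a non-zero homogeneous minimiser.
\end{thmx}

Both results follow from an epiperimetric inequality. Fix $\alpha>0$ and put $\mu=\alpha(\alpha+1)$, $\bar\alpha=2\alpha+1$. Unlabelled norms $\|\cdot\|$ are $L^2$ norms. For $\phi\in W^{1,2}(S^2;\A_Q)$ set
$$F(\phi):=\int_{S^2}|\nabla\phi|^2-\mu|\phi|^2,\qquad \W(\phi):=\min\{\Dir(u;B^3_1):u|_{S^2}=\phi\}-\alpha\|\phi\|^2 .$$
The $\alpha$-homogeneous extension of $\phi$ shows that $\W(\phi)\leq F(\phi)/\bar\alpha$. We define the \textit{excess} by
$$\E(\phi):=\big(F(\phi)/\bar\alpha-\W(\phi)\big)^{1/2}.$$
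A \textit{gauge} is a non-decreasing $\Theta:[0,\infty)\to[0,\infty]$ such that $\sum_{j\geq j_0}2^j\Theta(2^{-j})<\infty$ for some $j_0$. Thus $\Theta(\sigma)=o(\sigma)$ as $\sigma\downarrow0$. The function $\sigma^2$ is a gauge, as are $C\Theta(C\sigma)$ and finite sums of gauges.

\begin{thmx}\label{thm:C}
There is a gauge $\Theta$, depending only on $\alpha$, $Q$ and $m$, such that
$$|F(\phi)|\leq\Theta(\E(\phi))\qquad\text{for all }\phi\in W^{1,2}(S^2;\A_Q)\text{ with }\|\phi\|=1 .$$
\end{thmx}

\subsection{Context and Earlier Results}

On two-dimensional domains, uniqueness of tangent maps and discreteness of the singular set are due to De Lellis--Spadaro \cite{DS}, following Chang \cite{Cha}. There the homogeneous minimisers can be listed. On domains of dimension $n\geq3$, the closest earlier result is that of Krummel--Wickramasekera \cite{KW}, who prove uniqueness, with a power rate, at $\mathcal H^{n-2}$-almost every branch point. The tangent maps at those points depend on only two variables. The singular set is countably $(n-2)$-rectifiable by \cite{KW} and by De Lellis--Marchese--Spadaro--Valtorta \cite{DMSV}.

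Simon's theorem \cite{Sim83} gives uniqueness in analytic variational problems when the cross-section is smooth and has multiplicity one. Neither condition is available here. A branch point of the cross-section can split into several. More seriously, once $Q\geq3$ an average-free tangent map can have a sheet of multiplicity greater than one, and nearby traces can then have arbitrarily many branch points.

The question is also the remaining issue for other multi-valued problems. Stanbury \cite[Remark 1.13]{Sta} reduces uniqueness of tangent maps for $Q$-valued $C^1$ harmonic functions to uniqueness for their derivatives, which are minimisers, and so obtains it everywhere when $n=2$. Theorem \ref{thm:A} supplies that input when $n=3$.

\subsection{The Present Work}

We deal with multiplicity by an idea from Minter's work \cite{Min} on stable varifolds near cones of density $5/2$, which builds on \cite{Sim93} and on the fine blow-ups of Wickramasekera \cite{Wic}. In \cite{Min} cones are graded by \textit{levels}, recording which sheets coincide. When a blow-up leaves sheets unresolved, one performs a finer blow-up, until every multiple sheet has split. We use this principle, but no theorem of \cite{Min}. Here the level is the largest number of sheets not yet separated, and up to $Q-1$ rounds are needed. The proof of Theorem \ref{thm:C} has four steps.

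\begin{enumerate}
\item[(1)] A trace with excess of order $\sigma$ is replaced by a \textit{$\sigma$-critical} trace $\psi$ (Section \ref{sec:crit}).
\item[(2)] By successively finer blow-ups, the graph of $\psi$ is covered by boundedly many pieces, in each of which the sheets are within $O(\sigma)$ of one another (Section \ref{sec:fine}). The main difficulty is that a finer blow-up has no a priori frequency bound. We obtain one by following any rapid growth from scale to scale, using that $S^2$ has no boundary.
\item[(3)] Averaging over these pieces gives a function on a cover of $S^2$ with boundedly many branch points (Section \ref{sec:cover}).
\item[(4)] On such covers a finite-dimensional reduction of $F$ is definable in an o-minimal structure, even as branch points collide. This gives a gradient inequality (Section \ref{sec:KL}).
\end{enumerate}

Several other ideas are borrowed. Step (1) is in the spirit of Ekeland's principle \cite{Eke}. We truncate the frequency as in \cite{CSS}, and count bad scales as in \cite{CN}. Colliding points are organised in a tree as in \cite{FM}. Lemma \ref{lem:KL} is Kurdyka's argument \cite{Kur} in a singular metric. Epiperimetric inequalities were derived from gradient inequalities in \cite{CSV}.

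\section{Notation and Preliminaries}\label{sec:prelim}

Constants $C$ depend only on $\alpha,Q,m$ unless we say otherwise. From now on $B_r(x)$ is a geodesic disc in $S^2$. We fix
$$\beta:=\frac1{4Q},\qquad\gamma:=\frac1{8\,Q!}<\beta .$$

\subsection{Multi-Valued Functions}

We use the calculus of \cite{DS}, and write $\G$ for the metric on $\A_Q$. If $p$ is $k$-valued with average $\bar p$ and average-free part $v$, then $|p|^2=k|\bar p|^2+|v|^2$, and likewise for gradients. We need the following facts.

\begin{enumerate}
\item[(Q1)] $\A_Q$ is bi-Lipschitz to a Lipschitz retract of a Euclidean space \cite[Theorem 2.1]{DS}. So one can \textit{interpolate} between $v$ and $v'$ using a function $0\leq\eta\leq1$. The result has gradient at most $C(|\nabla v|+|\nabla v'|+|\nabla\eta|\,\G(v,v'))$.
\item[(Q2)] Minimisers satisfy interior H\"older estimates and the inner and outer variation identities, and locally bounded sequences of minimisers subconverge to minimisers \cite[Chapter 3]{DS}.
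\item[(Q3)] In two dimensions, boundary data $g$ on a circle of radius $r$ have an extension to the disc with energy at most $Qr\int|\del_\tau g|^2$. Away from a discrete set, a minimiser consists locally of harmonic sheets which are pairwise identical or disjoint. A non-zero average-free minimiser on a connected domain has isolated zeros. See \cite[Proposition 3.10, Theorem 0.12, Proposition 3.22]{DS}.
\item[(Q4)] A H\"older $Q$-valued function on an interval is a sum of $Q$ continuous functions \cite{DGT}.
\end{enumerate}

\subsection{Asymptotic Notation, Cores and Necks}\label{sec:trees}

In compactness arguments all objects depend on a suppressed index, and limits are taken along a fixed ultrafilter (non-principal, in the case of sequences). We write $a\lesssim b$ if $a/b$ has a finite limit, $a\ll b$ if the limit is zero, and $a\approx b$ if $a\lesssim b\lesssim a$. A choice among finitely many alternatives may be taken independent of the index.

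We shall use a \textit{diagonal principle}. Suppose a condition on points becomes weaker as a parameter $K$ increases, and that each sequence of points satisfies it for some $K$. Then one $K$ works for all points, for a set of indices in the ultrafilter. To see this, choose a nearly worst point for each index.

Let $a_1,\dots,a_k\in S^2$ be distinct points depending on the index. A \textit{node} is a subset $S$ of at least two of them whose diameter $\epsilon_S$ is $\ll1$ and is $\ll$ its distance from the other points. Choose a member $c_S$ of each node. Nodes are nested or disjoint, and form a tree once we add a \textit{root} with $\epsilon_S=1$. The \textit{children} of $S$ are the maximal nodes below it, together with those points of $S$ lying in no such node. For a point $T$ put $c_T=T$ and $\epsilon_T=0$.

Fix a small $\delta>0$. The \textit{neck} of a child $T$ of $S$ is the annulus with centre $c_T$ and radii $\epsilon_T/\delta$ and $\delta\epsilon_S$. Removing the necks and the points $a_i$ leaves one \textit{core} for each node and one for the root. Rescaled by $\epsilon_S^{-1}$, the core of $S$ converges to a smooth compact domain.

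\subsection{Definable Functions}

\textit{Definable} refers to the o-minimal structure $\R_{\rm an,exp}$ \cite{DM94,DM96}. Semialgebraic functions, $\log$, and restrictions of analytic functions to compact boxes are definable. So is anything obtained from these by first-order formulas, such as infima and derivatives. A definable family of non-empty sets has a definable selection. A definable function on $(0,1)$ is $C^1$ and monotone near $0$.

\subsection{Minimisers on a Cylinder}

Let $V$ be a $k$-valued minimiser on $\R\times(\R/2\pi q\Z)$, where $qk\leq Q$. We call $V$ \textit{homogeneous} if $V(t+s,\vt)=e^{\lambda s}V(t,\vt)$ for some $\lambda$. In that case the discrete sets in (Q3) are translation invariant, hence empty. The sheets are harmonic and close up after at most $Q$ turns, so $\lambda\in\Z/Q!$ unless $V=0$.

\begin{lemma}\label{lem:cyl}
Let $V$ be a non-zero average-free minimiser on such a cylinder. Then the limits $\lambda_\pm:=\lim_{t\to\pm\infty}t^{-1}\log\max_\vt|V(t,\vt)|$ exist in $(\Z/Q!)\cup\{\pm\infty\}$. Moreover $\lambda_-\leq\lambda_+$, with equality only if $V$ is homogeneous.
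\end{lemma}

\begin{proof}
Let $h,E,E_t$ be the integrals in $\vt$ of $|V|^2,|\nabla V|^2,|\del_tV|^2$. We have $h>0$ by (Q3). The variation identities say that $h''=2E$ and that $P:=2E_t-E$ is constant. With $N:=h'/2h$ and $X^2:=h^{-1}\int|\del_tV-NV|^2\,d\vt$, this gives
$$N'=2X^2-P/h .$$
Since $h''\geq2|P|$, the function $P/h$ is integrable on $\R$. So $N$ has limits at $\pm\infty$, and by (Q2) these are $\lambda_\pm$. If one is finite, then $X^2$ is integrable at that end. Normalised translates of $V$ then subconverge to a non-zero homogeneous minimiser of that degree, which therefore lies in $\Z/Q!$.

If $P\leq0$, the remaining claims follow from the formula for $N'$. If $P>0$, then $h\to\infty$ at both ends, so $\lambda_-\leq0\leq\lambda_+$. We must exclude $\lambda_-=\lambda_+=0$.

Put $S(T)=h(T)+h(-T)$, so that the energy on $\{|t|<T\}$ is $S'(T)/2$. Choose values $V_\pm$ of $V(\pm T,\cdot)$ with $2\pi q|V_\pm|^2=h(\pm T)$. They are average-free, so averaging over all matchings gives $\G(V_-,V_+)^2\leq|V_-|^2+|V_+|^2$. Interpolate from $V(\pm T,\cdot)$ to $V_\pm$ on collars of unit length, and join $V_-$ to $V_+$ by a geodesic. By (Q1) and minimality,
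$$S'\leq S/(T-1)+CS''\qquad\text{for a.e. }T>1 .$$
As $h''=2E\geq(h')^2/2h$, the functions $\sqrt h$ and $\sqrt S$ are convex. Since $S\to\infty$, it follows that $S'\geq\frac32S/(T-1)$ for large $T$. Thus $S'\leq3CS''$, and $S$ grows exponentially.
\end{proof}

\section{Almost Critical Traces}\label{sec:crit}

\subsection{Selection}

A \textit{deformation} of duration $\tau$ is a map $w\in W^{1,2}((0,\tau)\times S^2;\A_Q)$ whose traces $w_0,w_\tau$ lie in $W^{1,2}(S^2;\A_Q)$. Put $\Lambda:=2\bar\alpha e^{\bar\alpha}$.

\begin{defn}
Let $\sigma\in(0,1)$. A map $\psi\in W^{1,2}(S^2;\A_Q)$ with $\|\psi\|\leq2$ is \textit{$\sigma$-critical} if every deformation with $w_0=\psi$ and $\tau\leq1/2$ obeys
\begin{equation}\label{E:crit}
F(\psi)-F(w_\tau)\leq\Lambda\int_0^\tau\|\del_tw\|^2+\sigma^2+(F(w_t)-F(\psi))^+\,dt .
\end{equation}
\end{defn}

\begin{lemma}\label{lem:select}
If $\|\phi\|=1$, $\sigma\in(0,1)$ and $2\E(\phi)^2\leq\sigma^2$, then there is a $\sigma$-critical $\psi$ with $|F(\psi)-F(\phi)|\leq\Lambda\sigma^2$.
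\end{lemma}

\begin{proof}
For deformations from $\phi$ of duration $T\in[0,1]$, let $I(w)$ be the integral in \eqref{E:crit} with $\phi$ in place of $\psi$. We minimise $J(w):=F(w_T)+\Lambda I(w)$. The trivial deformation is allowed, so we may restrict to those with $J(w)\leq F(\phi)$.

Continue $w$ constantly after time $T$, and put $u(e^{-t}x)=e^{-\alpha t}w_t(x)$. Integration by parts gives
$$\W(\phi)\leq\Dir(u)-\alpha=\int_0^\infty e^{-\bar\alpha t}\big(F(w_t)+\|\del_tw\|^2\big)dt\leq\frac{F(\phi)}{\bar\alpha}+I(w)-\frac2\Lambda\big(F(\phi)-F(w_T)\big).$$
Hence
$$\Lambda I(w)\leq F(\phi)-F(w_T)\leq\tfrac12\Lambda\big(I(w)+\E(\phi)^2\big).$$
So $I(w)\leq\sigma^2/2$. Consequently $T\leq1/2$, $\|w_t\|\leq2$ and $0\leq F(\phi)-F(w_T)\leq\Lambda\sigma^2$.

A minimising sequence therefore has bounded energy, as do its final traces. If $T\to0$ along it, the final traces tend to $\phi$ in $L^2$, and the trivial deformation is a minimum. Otherwise rescale to a common time interval. A subsequence converges in $L^2(S^2)$ at every time, and the limit is a minimum by lower semicontinuity and Fatou's lemma. Let $\psi$ be the final trace of a minimum. Appending a deformation of duration at most $1/2$, and using $F(\psi)\leq F(\phi)$, gives \eqref{E:crit}.
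\end{proof}

By Lemma \ref{lem:select}, Theorem \ref{thm:C} follows from the next result, whose proof occupies Sections \ref{sec:crit}--\ref{sec:KL}.

\begin{theorem}\label{thm:grad}
There is a gauge $\Theta$ such that $|F(\psi)|\leq\Theta(\sigma)$ for every $\sigma$-critical $\psi$.
\end{theorem}

From now on $\psi$ is $\sigma$-critical. Suppose that $\psi_s$ is a variation of $\psi$ with $\|\del_s\psi_s\|\leq L+o(1)$, along which $F$ is differentiable at $s=0$. Traversing $[0,s]$ in time $|s|L/\sigma$ in \eqref{E:crit}, and letting $s\to0$, gives
\begin{equation}\label{E:var}
\Big|\frac d{ds}\Big|_{s=0}F(\psi_s)\Big|\leq2\Lambda\sigma L .
\end{equation}
Taking $\psi_s=(1+s)\psi$ shows that $|F(\psi)|\leq C\sigma$, and so $\Dir(\psi)\leq C$.

\subsection{Packets and Initial Estimates}

\begin{defn}
Let $\pi:U\to S^2$ be a local isometry from a connected surface. A \textit{packet} with $k$ sheets is a continuous $p:U\to\A_k$ such that $\psi\circ\pi=p+p'$, where $\diam p(x)<\dist(p(x),p'(x))$ for all $x\in U$. We also require that distinct points of a fibre of $\pi$ carry disjoint sets of values. We allow $k=Q$, and always write $v$ for the average-free part of a packet.
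\end{defn}

Over a given point, two packets are nested or disjoint, and this relation is locally constant. A compactly supported change of $v$ among average-free maps defines a change of $\psi$, under which $F(\psi)$ and $F(v)$ change by the same amount.

\begin{lemma}\label{lem:basic}
There is $r_0>0$ such that the following hold for $r\leq r_0$, both for the average-free part $v$ of a packet and for $v=\psi$.
\begin{enumerate}
\item[(a)] Let $U$ be a disc, or a finite cover of an annulus, of outer radius $r$ and compactly contained in the domain of $v$. If $v'=v$ on $\del U$, then
$$\Dir(v;U)\leq\Dir(v';U)+Cr\big(\Dir(v;U)+\|v\|_{L^2(U)}^2+\sigma^2\big).$$
\item[(b)] If $v$ is defined on $B_r(x)$ and $A^2=r^{-2}\int_{B_r(x)}|v|^2+\sigma^2r$, then for $s\leq r/2$,
$$\sup_{B_{r/2}(x)}|v|\leq CA,\qquad\osc_{B_s(x)}v+\Dir(v;B_s(x))^{1/2}\leq C(s/r)^\beta A .$$
\item[(c)] Consider a sequence of discs or covered annuli, rescaled from a scale $r\ll1$. If $|v|+\sigma r^\gamma\lesssim A$ on compact subsets, then $v/A$ converges locally uniformly to a minimiser.
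\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $D=\Dir(v;U)$. We may assume that $\Dir(v';U)\leq D$ and, for a packet, that $v'$ is average-free. Poincar\'e's inequality gives $\|\G(v,v')\|^2\leq Cr^2D$. Interpolate from $v$ to $v'$ in time $r$, subtracting averages in the case of a packet. The intermediate maps have energy at most $CD$, and their squared $L^2$ speed is at most $CD$. Their squared $L^2$ norms differ from that of $v$ by at most $Cr(D+\|v\|^2_{L^2(U)})$. Now apply \eqref{E:crit}.

(b) Applying \eqref{E:var} to $(1+s\eta^2)v$, with $\eta$ a cut-off function, gives $\Dir(v;B_{7r/8}(x))\leq CA^2$. Let $D(s)$ be the energy on a disc of radius $s\leq r/8$ centred in $B_{3r/4}(x)$. By (a), and (Q3) in a conformal coordinate,
$$D(s)\leq2QsD'(s)+C(s/r)A^2.$$
Hence $D(s)\leq C(s/r)^{2\beta}A^2$, and Morrey's lemma gives (b).

(c) Convergence and local energy bounds follow from (b). The error in (a), divided by $A^2$, tends to zero. Given a competitor for the limit, choose $J$ disjoint collars around the region where it differs from the limit. On one of them, $v/A$ and the limit both have energy $O(1/J)$. Interpolate on that collar, apply (a), pass to the limit, and let $J\to\infty$.
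\end{proof}

In particular $\psi$ is uniformly $\beta$-H\"older, and
\begin{equation}\label{E:morrey}
\int_{B_r(x)}|\psi|^2+|\nabla\psi|^2\leq Cr^{2\beta}.
\end{equation}

\subsection{A Truncated Frequency Function}

Consider a packet on a punctured disc, or on a finite cover of an annulus, of outer radius at most $r_0$. Let $r$ be the distance to the centre. Use conformal coordinates $(t,\vt)$ with $e^t=2\tan(r/2)$, in which the area element is $\sin^2r\,dt\,d\vt$. Define $h,E,E_t$ and $P=2E_t-E$ for $v$ as in Lemma \ref{lem:cyl}, and set
$$\theta:=\sigma e^{\gamma t},\qquad H:=h+\theta^2,\qquad\hat E:=E+2\gamma^2\theta^2,\qquad N:=\frac{H'}{2H},$$
$$X^2:=\frac1H\Big(\int|\del_tv-Nv|^2\,d\vt+(\theta'-N\theta)^2\Big).$$
Apply \eqref{E:var} to the variations $(1+s\eta(t))v$ and $v(t+s\eta(t),\vt)$. By the Riesz representation theorem there are $f_1,f_2$, of norm at most $C\sigma$ in $L^2(dt)$, with
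$$\tfrac12h''=E-\mu h\sin^2r+f_1\sqrt h\,\sin r,\qquad P'=-\mu h'\sin^2r+f_2\sqrt{E_t}\,\sin r .$$
Put $\varepsilon(t):=r^{1-\gamma}(1+(|f_1|+|f_2|)/\sigma)$. Its $L^2$ norm on a unit interval about $t$ is at most $Cr^{1-\gamma}$. Since $\sigma r\leq Cr^{1-\gamma}\sqrt H$, we obtain
\begin{equation}\label{E:ode}
\tfrac12H''=\hat E+O(\varepsilon H),\qquad|P'|\leq C\varepsilon(H\hat E)^{1/2},\qquad N'=2X^2-P/H+O(\varepsilon).
\end{equation}
These formulas remain valid if $t$ is translated or reversed.

\begin{lemma}\label{lem:freq}
After decreasing $r_0$, the following hold.
\begin{enumerate}
\item[(a)] For a packet on a disc and $s\leq t$, we have $H(s)\leq2H(t)$, $N(s)\geq-1$, and
$$N(s)+\int_s^tX^2\leq C(2+N(t)).$$
\item[(b)] Consider a sequence of packets on covered annuli $\{-1\leq t<t_*\}$, with $t_*>2$ and either orientation of $t$. If $\max_{[0,2]}H\gg\max_{[-1,0]}H$, then $N\gg1$ and $H\gg\max_{[-1,0]}H$, uniformly on $[2,t_*)$.
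\end{enumerate}
\end{lemma}

\begin{proof}
(a) Near $-\infty$ the function $H$ is bounded and $\hat E$ is integrable, so $H'$ and $P$ tend to zero along a sequence. By \eqref{E:ode},
$$\tfrac12H'(t)=\int_{-\infty}^t\hat E+O(r^{1-\gamma})\sup_{s\leq t}H(s).$$
For small $r_0$, integration gives $H(s)\leq2H(t)$. Hence $N\geq-1$ and $\int_{-\infty}^t\hat E\leq(2+N)H$. The bound on $P'$ now gives $|P|\leq Cr^{1-\gamma}(2+N)H$. So $N'\geq2X^2-C\varepsilon(2+N)$, and Gr\"onwall's inequality applies.

(b) The running maximum of $H$ shows that there is $t_1\in[0,2]$ with
$$N(t_1)\gg1,\qquad H(t_1)=\max_{[-1,t_1]}H\gg\max_{[-1,0]}H.$$
By Lemma \ref{lem:basic}(b) there is $t_0\in(-1,0)$ with $\hat E(t_0)\leq CH(t_1)$. Then also $|P(t_0)|+|H'(t_0)|\leq CH(t_1)$.

Suppose $N\geq1$ on $[t_1,t]$. Then $H(s)\leq Ce^{-2(t-s)}H(t)$ on $[t_0,t]$, and therefore
$$\int_{t_0}^t\hat E\leq CN(t)H(t),\qquad\int_{t_0}^t\varepsilon^2H\leq Cr^{2-2\gamma}H(t).$$
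So $|P(t)|\leq CH(t_1)+Cr^{1-\gamma}N(t)H(t)$, and
$$N'\geq-C\varepsilon N-Ce^{-2(t-t_1)}.$$
Since $\int\varepsilon\leq C$, we get $N(t)\geq N(t_1)/C-C\gg1$. By continuity this holds for all $t\in[t_1,t_*)$.
\end{proof}

\begin{corollary}\label{cor:ucp}
Consider packets whose domains, rescaled from a scale $\rho\lesssim1$, converge to a connected surface. Suppose that $\sigma\rho^\gamma\ll A$ and that $|v|\lesssim A$ on compact subsets. If $|v|\ll A$ on one disc, then $|v|\ll A$ on every compact subset.
\end{corollary}

\begin{proof}
Take radii $s<s'$, both $\approx\rho$, with $2s'\leq r_0$ and $B_{2s'}(x)$ compactly contained in the domain. Suppose that $H\ll A^2$ at radius $s$ but not at radius $s'$. Then $N\gg1$ at some radius in between. By Lemma \ref{lem:freq}(a), $N\gg1$ between $s'$ and $2s'$, contradicting $|v|\lesssim A$. With Lemma \ref{lem:basic}(b), smallness therefore spreads along chains of discs.
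\end{proof}

\begin{lemma}\label{lem:count}
For each $L$ there is $K$ with the following property. Suppose that a packet on $B_{8R}$, $8R\leq r_0$, obeys $\sup_{B_{8R}}|v|\leq L(\sup_{B_R}|v|+\sigma R^\gamma)$. Then there is a set $Z'$ of at most $K$ points such that each $x\in B_R$ has a radius $s\in[\dist(x,Z')/K,R]$ with
\begin{equation}\label{E:scale}
\sup_{B_s(x)}|v|\leq2|v(x)|+\sigma s^\gamma .
\end{equation}
\end{lemma}

\begin{proof}
For any centre $x\in B_R$, Lemmas \ref{lem:basic}(b) and \ref{lem:freq}(a) show that the values of $H$ at radii $4R$ and $6R$ are comparable. So $N$ and $\int X^2$ are at most $C(L)$ below radius $4R$. Let $s(x)$ be the largest $s\leq R$ obeying \eqref{E:scale}. As $\beta>\gamma$, we have $\inf s(x)>0$.

We claim that there is $\eta=\eta(L)>0$ such that, if $x,x'\in B_R$ are at distance $r\leq\eta$ and $s(x')\leq\eta r$, then the integral of $X^2$ about $x$ between radii $r/2$ and $2r$ is at least $\eta$.

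If not, take counterexamples with $\eta\to0$, rescale by $r$, and divide by the value of $\sqrt H$ at radius $r$. Then $v$ converges to a minimiser $V$ on the disc of radius $2$, and $\sigma r^\gamma$ to some $b\geq0$, with $(V,b)\neq0$. Since \eqref{E:scale} fails at $x'$ for radii above $s(x')$,
$$\sup_{B_s(x')}|V|\geq2|V(x')|+bs^\gamma\qquad\text{for all small }s .$$
As $V$ is $\beta$-H\"older, $V(x')=0$ and $b=0$. As $\int X^2\to0$, the restrictions of $V$ to the circles about $x$ with radii in $(1/2,2)$ are positive multiples of one another. So $V$ vanishes on a segment, contrary to (Q3). This proves the claim.

Choose $x_1,x_2,\dots$ in turn, with $x_i$ minimising $s$ up to a factor $2$ on the set
$$\{x\in B_R:\ \eta\dist(x,x_j)>2s(x)\text{ for all }j<i\},$$
for as long as this set is non-empty. Then $s(x_i)\leq\eta\dist(x_i,x_j)$ whenever $i\neq j$. By the claim, the distances from any one $x_i$ to the others meet at most $C(L)$ dyadic intervals.

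This bounds the number of points. Indeed, a finite set has a subset containing a fixed fraction of its points and having at most $1/8$ of its diameter. If we can pass to such a subset $l$ times and keep two points, then a point of the last subset sees distances in $l$ different dyadic intervals. So the selection stops after boundedly many steps, and $Z'=\{x_i\}$ has the required property.
\end{proof}

\section{The Successively Finer Blow-Ups}\label{sec:fine}

Let $\Gamma:=\{(x,y):x\in S^2,\ y\text{ a value of }\psi(x)\}$. A \textit{cell} is a packet on a disc $B_{4R}$, or on a finite cover of an annulus $\{R_1/4<r<4R_2\}$, of outer radius at most $r_0$. Its \textit{inner part} is $\overline B_R$ or $\{R_1\leq r\leq R_2\}$ respectively. Its \textit{scale} is the constant $R$ or the function $r$ respectively. Put $R_*:=\sigma^{1/(\beta-\gamma)}$.

\begin{theorem}\label{thm:cells}
There are $K$ and $\sigma_0>0$ such that, if $\psi$ is $\sigma$-critical with $\sigma\leq\sigma_0$, then $\Gamma$ is covered by the graphs of at most $K$ cells over their inner parts. These cells have $R,R_1\geq R_*$, and their average-free parts $v_l$ and scales $\rho_l$ obey
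$$|v_l|\leq K\sigma\rho_l^\gamma .$$
\end{theorem}

It suffices to find such a $K$ along the ultrafilter for an arbitrary sequence of $\sigma$-critical maps with $\sigma\to0$. We fix such a sequence throughout this section. A ``point'' will mean a sequence of points.

\subsection{Windows and Levels}

Let $Z$ be a non-empty finite set of points of $S^2$. Put
$$\rho:=\dist(\cdot,Z),\qquad\theta:=\sigma\rho^\gamma,$$
and give $S^2\setminus Z$ the \textit{Whitney metric} $ds/\rho$. A \textit{window} is a class of points at bounded Whitney distance from one another. Rescaled by $\rho$, it converges to a punctured sphere or plane. ``Discs'' and ``compact subsets'' of a window refer to this limit.

The finitely many windows containing the cores of $Z$ are called \textit{thick}. Any other window lies in a neck, at unbounded Whitney distance from both ends, and is called a \textit{neck window}. There $\rho\ll1$, and the limit is conformally a cylinder.

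A \textit{bounded path} is a path in $\Gamma$ whose projection has bounded Whitney length. By (Q4), paths of finite length in $S^2$ lift to $\Gamma$ through any initial value.

For $(x,y)\in\Gamma$, list the distances from $y$ to the values of $\psi(x)$, with multiplicity, as $0=D_1\leq\dots\leq D_Q$. Set $d_j:=D_j+\theta$ and $d_{Q+1}:=\infty$. If $d_j\ll d_{j+1}$ at $(x,y)$, the $j$ values nearest to $y$ form a \textit{$j$-cluster}. Consider the following property of $Z$.

\begin{enumerate}
\item[$(R_j)$] For every $(x,y)\in\Gamma$ with $x\notin Z$ there is a packet through $(x,y)$, with at least $j$ sheets, on a disc $B_r(x)$ with $\rho(x)\lesssim r\leq r_0$, such that $\sup|v|\lesssim D_j(x,y)+\sigma r^\gamma$.
\end{enumerate}

The constants here are uniform, by the diagonal principle. Lemma \ref{lem:basic}(b) gives
\begin{equation}\label{E:osc}
\osc_{B_s(x)}v\lesssim(s/r)^{\beta-\gamma}\big(D_j(x,y)+\sigma s^\gamma\big)\qquad(s\leq r/2).
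\end{equation}
Along a path in $\Gamma$ over $B_s(x)$ starting at $(x,y)$, the function $D_j$ changes by at most $C\osc_{B_s(x)}v$. Taking $s=c\rho(x)$, with $c>0$ small and independent of the point, we see that $(R_j)$ implies:
\begin{enumerate}
\item[(P1)] the values of $d_j$ along any bounded path are comparable;
\item[(P2)] a $(j-1)$-cluster at $x$ extends to a packet on $B_{c\rho(x)}(x)$ with $|v|\lesssim d_j$.
\end{enumerate}

Suppose $(R_i)$ holds for all $j\leq i\leq Q$. By (P1), a $j$-cluster continues along all bounded paths. It thus defines a packet on each compact part of a finite cover of its window, and $|v|\lesssim d_j$ there. In a neck window, $v/d_j(x,y)$ converges to a minimiser on a cylinder by Lemma \ref{lem:basic}(c). Our second property is:

\begin{enumerate}
\item[$(C_j)$] For every $j$-cluster in a neck window, this limit is homogeneous (possibly zero).
\end{enumerate}

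\begin{defn}
We say that $Z$ has \textit{level $k$} if $(R_j)$ and $(C_j)$ hold for $k<j\leq Q$.
\end{defn}

Any single point has level $Q$. Our aim is to reach level $1$ by adding finitely many points.

\begin{lemma}\label{lem:enlarge}
If $Z$ has level $k$, then so does every finite $Z'\supset Z$.
\end{lemma}

\begin{proof}
Primes will refer to $Z'$. Clearly $(R_j)$ persists. A neck window of $Z'$ with $\rho'\approx\rho$ is a neck window of $Z$ with the same clusters. If instead $\rho'\ll\rho$, then \eqref{E:osc} shows that the oscillation of $v$ on compact subsets of the window is $\ll d_j'$. So the limit in $(C_j)$ is constant.
\end{proof}

\subsection{Existence of the Next Blow-Up}

Let $Z$ have level $k\geq2$. We call a $k$-cluster \textit{collapsed} if its extension in (P2) obeys $|v|\ll d_{k+1}$. For $k=Q$ the extension is $\psi$ itself, and it is always collapsed. By Corollary \ref{cor:ucp} it is enough that $|v|\ll d_{k+1}$ on some smaller disc. Using (P2) repeatedly, we see that a collapsed cluster continues, and stays collapsed, over a finite cover of its whole window.

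These are the multiple sheets which the coarser blow-ups leave unresolved. The next lemma shows that each has a non-trivial blow-up at its own size, unless that size is $\lesssim\theta$.

\begin{lemma}\label{lem:tame}
For each collapsed $k$-cluster there is $A$ such that $\sup_B|v|+\theta\approx A$ for every disc $B$ in the cover of its window.
\end{lemma}

\begin{proof}
Call the packet \textit{wild} if this fails. Then there are discs $B,B'$ with $\sup_B|v|+\theta\ll\sup_{B'}|v|$. Let $\Omega$ be a compact set containing both, and $\Omega'$ a connected, relatively compact neighbourhood of $\Omega$. Corollary \ref{cor:ucp} implies
\begin{equation}\label{E:wild}
\sup_{\Omega'}|v|\gg\sup_\Omega|v|+\theta .
\end{equation}

Suppose a wild packet exists. By Lemma \ref{lem:enlarge} we may add a point to $Z$ to make its window thick. There are only finitely many collapsed packets over thick windows. Choose $\delta$ in Section \ref{sec:trees} so small that \eqref{E:wild} holds for each wild one, with $\Omega$ the part of its domain over the core. Among them choose $p$ with $M:=\sup_\Omega(|v|+\theta)$ maximal.

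Each end of the domain of $p$ covers the beginning of a neck. Parametrise this neck by $0\leq t\leq L\leq\infty$, with $t$ increasing away from the core. Apply \eqref{E:wild} with $\Omega'$ obtained by adding the collars $\{t<1\}$ to $\Omega$. By Lemma \ref{lem:basic}(b), in one of the ends
$$\max_{[0,2]}H\gg M^2\gtrsim\max_{[-1,0]}H .$$
Let $t_*\leq L+1$ be maximal such that $p$ continues as a packet to $\{t<t_*\}$ in this end. Then $t_*\gg1$. By Lemma \ref{lem:freq}(b), $N\gg1$ on $[2,t_*)$. Its proof, with $t_1$ chosen so that $H(t_1)\gg M^2$, also gives $H\gg M^2$ there. Since $H$ is bounded, $t_*<\infty$.

Near $t_*$ we have $\sqrt H\lesssim d_{k+1}$, by the definition of a packet and (P1). As $N\gg1$, it follows that $\sqrt H\ll d_{k+1}$ on $[t_*-4,t_*-1]$. So $p$ is collapsed in the window of $t_*$, and continues beyond $t_*$. Thus $t_*=L+1$.

We have therefore reached a collapsed packet over the next core. It is wild because $N\gg1$, and its value of $M$ is larger than that of $p$. This is a contradiction.
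\end{proof}

\subsection{Blow-Ups Along a Neck}

In a neck window every $k$-cluster is collapsed. Indeed, if $k<Q$, let $i>k$ be least with $d_i\ll d_{i+1}$, so that $d_i\approx d_{k+1}$. The limit of the $i$-cluster is homogeneous by $(C_i)$, and it has a value of multiplicity $k$. Having no singular points, it keeps this multiplicity nearby.

By Lemmas \ref{lem:tame} and \ref{lem:basic}(c), a $k$-cluster in a neck window has a \textit{fine blow-up} $(V,b)\neq0$, defined on a cylinder by
$$v/A\to V,\qquad\theta/A\to be^{\gamma t}.$$
We call it \textit{pure} if $V=0$, or if $b=0$ and $V$ is homogeneous.

\begin{lemma}\label{lem:pure}
Only finitely many neck windows contain a $k$-cluster whose fine blow-up is not pure.
\end{lemma}

\begin{proof}
Fix a neck and a radial segment $x(t)$ crossing it, with $t$ increasing outwards. By (Q4), the values of $\psi$ along the segment form $Q$ continuous curves. Fix one of them, $y(t)$. It suffices to count the windows in which $y(t)$ belongs to such a cluster.

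Let $f(t)$ be the logarithm of the maximum of $d_k$ on the path component through $y(t)$ of the part of $\Gamma$ over the circle $t$. We claim that in each neck window $f(t+s)-f(t)$ has a finite limit $f_\infty(s)$, whose slopes $\lambda_\pm:=\lim_{s\to\pm\infty}f_\infty(s)/s$ obey
\begin{equation}\label{E:slopes}
\lambda_\pm\in\gamma\Z\cup\{\pm\infty\},\qquad\lambda_-\leq\lambda_+ .
\end{equation}
Suppose first that $y(t)$ lies in a $k$-cluster. There $D_k$ and $|v|$ are comparable, with constants depending only on $Q$. So
$$f_\infty(s)=\log\big(\max_\vt|V(s,\vt)|+be^{\gamma s}\big)+O(1),$$
and Lemma \ref{lem:cyl} gives \eqref{E:slopes}. Since $\gamma\notin\Z/Q!$, it also gives $\lambda_+-\lambda_-\geq\gamma$ if the blow-up is not pure. If $y(t)$ does not lie in a $k$-cluster, it lies in an $i$-cluster with $i>k$ and $d_i\approx d_k$. By $(C_i)$ we then have $f_\infty(s)=\log(ae^{\lambda s}+be^{\gamma s})$, with $a,b\geq0$, $a+b=1$ and $\lambda\in\Z/Q!$. This proves the claim.

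By the diagonal principle there is one constant $K$ with $|f(t+1)-f(t)|\leq K$ in all neck windows. So all the slopes lie in $[-K,K]$.

Now let $t_1<t_2$ lie in different neck windows. We show that $\lambda_+(t_1)\leq\lambda_-(t_2)$. Otherwise choose $\nu\notin\gamma\Z$ strictly between these numbers, and a point where $f(t)-\nu t$ is within $1$ of its supremum on $[t_1,t_2]$. By the choice of $\nu$, this point is at unbounded distance from $t_1$ and $t_2$. In its window, $f_\infty(s)-\nu s$ is bounded above on $\R$. Hence $\lambda_+\leq\nu\leq\lambda_-$ there, contradicting \eqref{E:slopes}.

So the slopes increase along the neck, by at least $\gamma$ in each window being counted. There are at most $2K/\gamma$ such windows.
\end{proof}

\subsection{Lowering the Level}

\begin{prop}\label{prop:level}
A set of level $k\geq2$ is contained in a finite set of level $k-1$.
\end{prop}

\begin{proof}
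\textbf{Step 1: $(R_k)$.} At points where $d_k\approx d_{k+1}$, the conclusion of $(R_k)$ follows from $(R_{k+1})$. At a $k$-cluster with pure blow-up it holds too, as $V$ then vanishes either everywhere or nowhere. By Lemma \ref{lem:pure} and the diagonal principle, it remains to treat $k$-clusters in fixed compact subsets of finitely many windows.

Cover these subsets by finitely many discs $B_R$, with $R\approx\rho$ so small that, by (P2), any $k$-cluster over $B_R$ extends to a packet on $B_{16R}$. At most $Q$ packets arise on each disc. The collapsed ones satisfy the hypothesis of Lemma \ref{lem:count}, for some fixed $L$, by Lemma \ref{lem:tame}. For the others, Corollary \ref{cor:ucp} gives
$$\sup_{B_R}|v|\approx d_{k+1}\gtrsim\sup_{B_{8R}}|v|,$$
so they satisfy it as well. Add to $Z$ all the points provided by Lemma \ref{lem:count}. The resulting set $Z'$ satisfies $(R_k)$, and has level $k$ by Lemma \ref{lem:enlarge}.

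\textbf{Step 2: $(C_k)$.} Apply Lemma \ref{lem:pure} to $Z'$, and form $Z''$ by adding one point in each exceptional window. A neck window of $Z''$ with $\rho''\approx\rho'$ is a non-exceptional neck window of $Z'$, so $(C_k)$ holds in it. If $\rho''\ll\rho'$, the limit is constant by \eqref{E:osc}, as in Lemma \ref{lem:enlarge}. So $Z''$ has level $k-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cells}]
By Proposition \ref{prop:level} there is a set $Z$ of level $1$. It has level $k$ for every $k$, so Lemma \ref{lem:pure} applies for all $k\geq2$. If $D_j\approx\theta$ at a point of a neck window, then the smallest cluster there with at least $j$ values has a blow-up which is not pure.

By the diagonal principle, outside fixed compact subsets of finitely many windows, no distance between two values of $\psi$ lies in $[\theta,10\theta]$. There the relation $|y-y'|<\theta$ is an equivalence relation. Its classes form packets on covers of finitely many annuli and punctured discs, with $|v|\lesssim\theta$.

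Cover enlargements of the compact subsets by finitely many small discs $B_R$ with $R\approx\rho$. For each value over the centre take the least $j$ with $d_j\ll d_{j+1}$, so that $d_j\approx d_1=\theta$. By (P1), this cluster extends to a packet on $B_{4R}$ with $|v|\lesssim\theta$.

It remains to remove scales below $R_*$. On any disc $B_{4R_*}$ we have $\osc\psi\leq CR_*^\beta=C\sigma R_*^\gamma$. Grouping the values at the centre according to a large gap in their mutual distances splits $\psi$ on this disc into packets with $|v|\leq C\sigma R_*^\gamma$. Use these to replace the discs with $R<R_*$, and the parts $\{r<R_*\}$ of the annuli together with the points of $Z$.
\end{proof}

\section{A Cover with Boundedly Many Branch Points}\label{sec:cover}

A \textit{cover} $Y$ is a branched covering of $S^2$ of degree $Q$, possibly disconnected, with the pulled-back metric. We use $F$ also for the corresponding quadratic and bilinear forms on $W^{1,2}(Y;\R^m)$. Applying Sobolev's inequality on $S^2$ to the fibrewise norm of $\zeta$ gives
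\begin{equation}\label{E:sob}
\|\zeta\|_{L^p(Y)}\leq C(p)\|\zeta\|_{W^{1,2}(Y)}\qquad(p<\infty),
\end{equation}
uniformly in $Y$.

\begin{prop}\label{prop:cover}
Let $\psi$ be $\sigma$-critical, with $\sigma\leq\sigma_0$. Then there are a cover $Y$, unbranched outside at most $C$ points at mutual distance at least $R_*/C$, a function $\tilde\psi\in W^{1,2}(Y;\R^m)$, and a measurable matching of the sheets of $Y$ with the values of $\psi$, such that:
\begin{enumerate}
\item[(a)] $\|\tilde\psi-\psi\|+\|\nabla\tilde\psi-\nabla\psi\|\leq C\sigma$;
\item[(b)] $|F(\tilde\psi)-F(\psi)|\leq C\sigma^2$;
\item[(c)] $|F(\tilde\psi,\zeta)|\leq C\sigma\|\zeta\|_{W^{1,2}}$ for all $\zeta\in W^{1,2}(Y;\R^m)$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1: Averaging.} On each cell of Theorem \ref{thm:cells} choose a smooth $0\leq\chi_l\leq1$ with $|\nabla\chi_l|\leq C/\rho_l$. We take it equal to $1$ on $B_{2R}$ or $\{R_1/2<r<2R_2\}$, and supported in $B_{3R}$ or $\{R_1/3<r<3R_2\}$. Lemma \ref{lem:basic}(b), summed over dyadic scales, gives
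\begin{equation}\label{E:small}
\int_{{\rm spt}\,\chi_l}\rho_l^{-\gamma}\big(|\nabla v_l|^2+\rho_l^{-2}|v_l|^2\big)\leq C\sigma^2 .
\end{equation}
Over a point $x$, consider functions on the $Q$ values of $\psi(x)$. Let $\mathsf E_l$ average such a function over the $l$th packet and leave it unchanged elsewhere. Here, and in the sums below, each preimage of $x$ in a cell is counted separately. Packets are nested or disjoint, so the $\mathsf E_l$ are commuting orthogonal projections. Put
$$\mathsf P(x):=\prod_l\big(1-\chi_l(1-\mathsf E_l)\big).$$
This operator is symmetric and has norm at most $1$. Moreover
\begin{equation}\label{E:P}
1-\mathsf P=\sum_l\chi_l(1-\mathsf E_l)\mathsf B_l,\qquad\nabla\mathsf P=\sum_l\nabla\chi_l\,(1-\mathsf E_l)\mathsf B_l',
\end{equation}
where $\mathsf B_l,\mathsf B_l'$ have norm at most $1$ and commute with $\mathsf E_l$. Note that $(1-\mathsf E_l)\psi=v_l$ and $(1-\mathsf E_l)\nabla\psi=\nabla v_l$.

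\textbf{Step 2: The cover.} Triangulate $S^2$ with at most $C$ faces, compatibly with the boundedly many circles bounding the inner parts. Over each face the maximal packets, among those whose inner parts cover it, decompose $\psi$. Their cut-off functions equal $1$ within distance $R_*/2$ of the face.

Choose a point $a_i$ inside each face. Moving the triangulation by a homeomorphism with displacement at most $R_*/10$, we can make the $a_i$ have mutual distance at least $R_*/C$. Over a neighbourhood of each face, $\psi$ is still a sum of packets whose cut-off functions equal $1$.

Label the values of $\psi$ at the vertices, and use (Q4) on the edges. The edges can be taken Lipschitz, but in any case this only requires a continuous selection along an arc. We obtain a $Q$-sheeted covering of the $1$-skeleton whose sheets are matched with the values of $\psi$. Over the boundary of a face it splits according to the packets of that face. Fill in each boundary circle with a disc branched only over $a_i$. This defines $Y$.

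Over the inside of a face, match sheets with values measurably in any way which respects these packets. The choice does not affect $\mathsf P$, which absorbs the averaging over them. Near any point, use the maximal packets among those of the adjacent faces. Then $\psi$ and $Y$ split in corresponding ways, and $\mathsf P$ acts on the averages over the pieces by a matrix of smooth functions. Hence $\tilde\psi:=\mathsf P\psi$ lies in $W^{1,2}(Y;\R^m)$. Likewise, for $\zeta\in W^{1,2}(Y;\R^m)$, the variation $\psi+s\mathsf P\zeta$ locally translates each packet by a $W^{1,2}$ function, and so is admissible in \eqref{E:var}.

\textbf{Step 3: The estimates.} We have $\nabla\tilde\psi=\mathsf P\nabla\psi+(\nabla\mathsf P)\psi$, so \eqref{E:small} and \eqref{E:P} give (a). Since $1-\mathsf E_l$ is a projection, \eqref{E:P} also gives
$$|\psi\cdot(\tilde\psi-\psi)|+|\nabla\psi\cdot(\nabla\tilde\psi-\nabla\psi)|\leq C\sum_l\mathbf 1_{{\rm spt}\,\chi_l}\big(|\nabla v_l|^2+\rho_l^{-2}|v_l|^2\big),$$
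which with (a) proves (b). Finally, by the symmetry of $\mathsf P$,
$$|F(\tilde\psi,\zeta)-F(\psi,\mathsf P\zeta)|\leq C\sum_l\int|\nabla\chi_l|\big(|v_l||\nabla\zeta|+|\nabla v_l||\zeta|\big).$$
We have $|F(\psi,\mathsf P\zeta)|\leq C\sigma\|\zeta\|$ by \eqref{E:var}. The function $\rho_l^{\gamma/2-1}$ is uniformly bounded in $L^{p}({\rm spt}\,\chi_l)$ for some $p>2$. So \eqref{E:small} and \eqref{E:sob} bound the right-hand side by $C\sigma\|\zeta\|_{W^{1,2}}$.
\end{proof}

\section{The Gradient Inequality}\label{sec:KL}

\subsection{Finite-Dimensional Reduction}

Fix $k$, and consider covers $Y$ unbranched outside distinct points $a=(a_1,\dots,a_k)$. Take finitely many disjoint closed discs avoiding these points. Let $\mm(\zeta)$ be the vector of the quantities $|\Delta|^{-1/2}\int_\Delta\zeta$, where $\Delta$ runs over their lifts to $Y$.

Suppose the discs are small and omit only a set of small area. Poincar\'e's inequality on their lifts, and \eqref{E:sob} on the rest, give $\|\zeta\|^2\leq|\mm(\zeta)|^2+\|\zeta\|^2_{W^{1,2}}/(2\mu+2)$. Therefore
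\begin{equation}\label{E:coercive}
\mathcal B(\zeta):=F(\zeta)+(\mu+1)|\mm(\zeta)|^2\geq\tfrac12\|\zeta\|^2_{W^{1,2}} .
\end{equation}
The smallness required does not depend on $Y$. We can thus define
\begin{equation}\label{E:G}
G(\xi,a):=\min_\zeta\big(F(\zeta)+(\mu+1)|\mm(\zeta)-\xi|^2\big),
\end{equation}
which is a quadratic form in $\xi$.

\begin{defn}
A \textit{chart} consists of the following data, for which we require $G(\xi,a)$ to be definable:
\begin{enumerate}
\item[(i)] a stereographic coordinate $z$, and a bounded open definable set $\Omega\subset\mathbb C^k$ of tuples of distinct points;
\item[(ii)] a continuous family of covers $Y_a$, $a\in\Omega$;
\item[(iii)] fixed discs as above, at positive distance from all points occurring in $\Omega$, with continuously labelled lifts.
\end{enumerate}
\end{defn}

In a chart $G$ is smooth, as one sees by pulling nearby covers back by diffeomorphisms and using \eqref{E:coercive}.

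\begin{prop}\label{prop:charts}
For each $k$, finitely many charts contain all the pairs $(a,Y)$.
\end{prop}

\begin{proof}
Otherwise there is an ultrafilter on the set of pairs containing the complement of every chart. We construct a chart belonging to it. Choose $z$ so that the limits of the $a_i$ are finite, and choose the discs to avoid these limits. It suffices to treat scalar $\zeta$.

Form the tree of Section \ref{sec:trees}, with diameters measured in $z$ and with $c_S=0$ at the root. Measure radii about $c$ by $|z_c|$, where $z_c=(z-c)/(1+\bar cz)$. Here we remove only the necks of nodes; the other children remain as marked points of the cores. Take $\delta$ so small that the necks are far from the discs. The neck of a child $T$ of $S$ is $\{tR\leq|z_{c_T}|\leq R\}$, where $R=\delta\epsilon_S$ and $t=t_T\to0$.

Let $\mathbf p(a)$ be the list of all the quantities
$$c_S,\qquad\epsilon_S,\qquad(c_T-c_S)/\epsilon_S,\qquad t_T^{1/Q!},\qquad t_T\log t_T,\qquad1/\log t_T .$$
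This is a continuous definable function of $a$, with a finite limit $\mathbf p_0$. We let $\Omega$ be the set where $\mathbf p(a)$ is sufficiently close to $\mathbf p_0$. Below, the entries of $\mathbf p$ are treated as independent real variables.

\textbf{Step 1: The cores.} The circle $\{|z_c|=s\}$ is parametrised by
$$z=c+(1+|c|^2)\frac{se^{i\vt}}{1-\bar cse^{i\vt}}.$$
So in the coordinate $(z-c_S)/\epsilon_S$, the parametrised boundary circles, marked points and area element of the core of $S$ are analytic in $\mathbf p$ near $\mathbf p_0$. This remains true at $\epsilon_S=0$.

Multiply the displacements of the circles and marked points by fixed cut-off functions. This gives diffeomorphisms from the limiting core which are analytic in $\mathbf p$ with values in $C^1$, and which fix the discs. Extend them across the necks, preserving $\vt$ and affinely in the logarithm of the radius. We have then identified $(S^2,a)$ with a fixed model, continuously in $a\in\Omega$.

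The model has finitely many covers, so one of them corresponds to $Y$ along the ultrafilter. It defines the family $Y_a$. Let $\mathcal H$ be the $W^{1,2}$ space of its part over the limiting cores. The contribution of the cores to $\mathcal B$ is a bounded form on $\mathcal H$, analytic in $\mathbf p$.

\textbf{Step 2: The necks.} By \eqref{E:coercive} we can minimise $F$ on each component over a neck, with given boundary values. We show that the minimum is also analytic in $\mathbf p$. Put $r=|z_{c_T}|$. A Fourier mode has angular frequency $\nu\geq0$ in $\Z/Q!$, and solves
$$(r\del_r)^2f-\nu^2f+U(r^2)f=0,\qquad U(x):=4\mu x/(1+x)^2 .$$
It contributes a fixed multiple of the boundary term $[f\,r\del_rf]_{tR}^R$.

Give power series the Banach algebra norm $\|\sum c_jx^j\|_*=\sum|c_j|x_0^j$, with $x_0$ so small that $\eta:=\|U\|_*$ is small, and take $\delta^2<x_0/4$. Define $K_\pm x^j=x^j/(4j(j\pm\nu))$, or $0$ when the denominator vanishes. The operators $K_\pm$ and $x\del_xK_\pm$ are bounded uniformly in $\nu$.

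For $\nu>0$, solve by contraction
$$\Phi_+=1-K_+(U\Phi_+),\qquad\Phi_-=1-K_-\big(U\Phi_-+\omega x^\nu(2\nu\Phi_++4x\Phi_+')\big).$$
Here $\omega=0$ if $\nu\notin\Z$, and otherwise $-2\nu\omega$ is the coefficient of $x^\nu$ in $U\Phi_-$. Uniformly in $\nu$,
$$\|\Phi_\pm-1\|_*+\|x\Phi_\pm'\|_*+|\omega|x_0^\nu\leq C\eta .$$
Direct substitution shows that the following are solutions:
$$f_+=(r/R)^\nu\Phi_+(r^2),\qquad f_-=(tR/r)^\nu\Phi_-(r^2)+\omega(tRr)^\nu\log(r/R)\,\Phi_+(r^2).$$
Their values and $r\del_r$-derivatives at $r=R$ and $r=tR$ are holomorphic functions of $(R,t^{1/Q!},t\log t)$ on a polydisc independent of $\nu$. On it the matrix of values is uniformly close to the identity, and the derivatives are $O(1+\nu)$.

For $\nu=0$ use the same $f_+$, together with
$$f_-=\frac{\log(r/R)\Phi_+(r^2)+\Phi_0(r^2)}{\log t},\qquad\Phi_0=-K_+(U\Phi_0+4x\Phi_+').$$
The boundary data are holomorphic in $(R,t^{1/Q!},1/\log t)$, and the matrix of values is close to $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$.

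Inverting these matrices, each mode contributes a quadratic form in its two boundary values which is holomorphic on a fixed polydisc and is $O(1+\nu)$. The sum is a bounded holomorphic family of forms on $H^{1/2}$ of the boundary circles, and hence on $\mathcal H$.

\textbf{Step 3: Conclusion.} We have reduced $\mathcal B$ to a form $\mathcal B_{\mathbf p}$ on $\mathcal H$, analytic near $\mathbf p_0$. By \eqref{E:coercive} and conformal invariance, $\mathcal B_{\mathbf p(a)}$ controls the Dirichlet energy on the cores uniformly. So $\mathcal B_{\mathbf p_0}$ does too. Hence, for $\mathbf p$ near $\mathbf p_0$, the form $\mathcal B_{\mathbf p}$ is coercive on the subspace of functions with mean zero on each component.

Minimising over this subspace in \eqref{E:G} leaves a quadratic form in $\xi$ and the finitely many means, with coefficients analytic in $\mathbf p$. Substituting $\mathbf p=\mathbf p(a)$ and minimising over the means shows that $G$ is definable.
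\end{proof}

\subsection{The Inequality in a Chart}

Fix a rational $\kappa\in(0,1)$ with $1-\kappa<\beta-\gamma$. For a tangent vector $\dot a$ at $a$, put
$$[\dot a]:=\max_i|\dot a_i|+\max_{i\neq j}\frac{|\dot a_i-\dot a_j|}{|a_i-a_j|^\kappa}.$$

\begin{lemma}\label{lem:KL}
For each chart there is a gauge $\Theta$ such that $|G(\xi,a)|\leq\Theta(s)$ whenever
\begin{equation}\label{E:slope}
|\xi|\leq2,\qquad|\del_\xi G|\leq s,\qquad|\del_aG(\dot a)|\leq s[\dot a]\ \text{ for all }\dot a .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Theta(s)$ be the supremum of $|G|$ subject to \eqref{E:slope}. It is definable and non-decreasing, and $\Theta(s)\leq s$ because $2G=\xi\cdot\del_\xi G$. Choose a definable curve $(\xi(s),a(s))$ obeying \eqref{E:slope} and $|G|\geq\Theta(s)/2$.

On some interval $(0,s_0]$ this curve is $C^1$, and the real coordinates of $\xi$, $a_i$ and $a_i-a_j$ are bounded and monotone, each vanishing identically or nowhere. For a non-vanishing coordinate $g$, both $|g'|$ and $|g'|/|g|^\kappa$ are integrable. So $\ell:=|\xi'|+[a']$ is integrable. Since $G\to0$ along the curve,
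$$\Theta(s)\leq2\int_0^s\tau\ell(\tau)\,d\tau,\qquad\text{and hence}\qquad\int_0^{s_0}\frac{\Theta(s)}{s^2}\,ds\leq2\int_0^{s_0}\ell<\infty .$$
Thus $\Theta$ is a gauge.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:grad}]
We may assume $\sigma\leq\sigma_0$. Take $Y$, $a$ and $\tilde\psi$ from Proposition \ref{prop:cover}. By Proposition \ref{prop:charts}, $(a,Y)$ lies in one of a fixed finite collection of charts.

Put $\xi=\mm(\tilde\psi)$, so that $|\xi|\leq\|\mathsf P\psi\|\leq2$, and let $\zeta$ attain the minimum in \eqref{E:G}. Its Euler--Lagrange equation gives $\mathcal B(\tilde\psi-\zeta,\cdot)=F(\tilde\psi,\cdot)$. By Proposition \ref{prop:cover}(c) and \eqref{E:coercive}, $\|\tilde\psi-\zeta\|_{W^{1,2}}\leq C\sigma$. Therefore
\begin{equation}\label{E:value}
G(\xi,a)=F(\tilde\psi)-\mathcal B(\tilde\psi-\zeta)=F(\psi)+O(\sigma^2),\qquad|\del_\xi G|=2(\mu+1)|\xi-\mm(\zeta)|\leq C\sigma .
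\end{equation}

It remains to estimate $\del_aG$. Let $\chi$ be a fixed cut-off function, equal to $1$ near all points occurring in $\Omega$ and vanishing on the discs and near $z=\infty$. Extend $\dot a$ to a smooth vector field by Shepard's interpolation formula:
$$\mathbf X:=\chi\sum_iw_i\dot a_i,\qquad w_i:=\frac{|z-a_i|^{-2}}{\sum_j|z-a_j|^{-2}}.$$
Let $d(z)=|z-a_{i_0}|$ be the distance to the nearest $a_i$. Then $|\nabla w_i|\leq4d/|z-a_i|^2$, and $\sum_i\nabla w_i\,\dot a_i=\sum_{i\neq i_0}\nabla w_i\,(\dot a_i-\dot a_{i_0})$. For $i\neq i_0$ we have $2|z-a_i|\geq|a_i-a_{i_0}|\geq R_*/C$. Since $R_*^{\kappa-1}\leq\sigma^{-1}$, it follows that
$$|\mathbf X|\leq C[\dot a],\qquad|\nabla\mathbf X|\leq C[\dot a]\min\{d^{\kappa-1},\sigma^{-1}\}.$$

Let $\mathcal S(\zeta)$ and $\mathcal S(\psi)$ be the first variations of $F$ when $\zeta$ and $\psi$ are transported by the flow of $\mathbf X$. The flow fixes the discs, so $\del_aG(\dot a)=\mathcal S(\zeta)$. By \eqref{E:var}, $|\mathcal S(\psi)|\leq C\sigma[\dot a]$.

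The integrand of $\mathcal S$ is quadratic in the function and its gradient, with coefficients bounded by $C|\nabla\mathbf X|$. By Proposition \ref{prop:cover}(a), the values and gradients of $\zeta$ and $\psi$ differ by $O(\sigma)$ in $L^2$. Hence
$$|\mathcal S(\zeta)-\mathcal S(\psi)|\leq C\sigma\big\||\nabla\mathbf X|(|\psi|+|\nabla\psi|)\big\|+C\sigma^2\sup|\nabla\mathbf X|\leq C\sigma[\dot a].$$
The last step uses \eqref{E:morrey} on dyadic annuli about the $a_i$, and $1-\kappa<\beta$.

So \eqref{E:slope} holds with $s=C\sigma$. Lemma \ref{lem:KL} and \eqref{E:value} give $|F(\psi)|\leq\Theta(C\sigma)+C\sigma^2$, where $\Theta$ is the sum of the gauges of the finitely many charts.
\end{proof}

This completes the proof of Theorem \ref{thm:C}.

\section{Proof of the Main Theorems}

Let $u$ be a non-zero minimiser near $0\in\R^3$. Define $\phi_r=u(r\,\cdot)|_{S^2}$, $\omega_r=\phi_r/\|\phi_r\|$, and
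$$N(r):=\frac{\Dir(u;B^3_r)}{r\|\phi_r\|^2},\qquad X(r):=\|r\del_r\omega_r\| .$$
The variation identities \cite[Proposition 3.2]{DS} give, for a.e.\ $r$,
\begin{equation}\label{E:almgren}
r\del_r\log\|\phi_r\|=N,\qquad rN'=2X^2,\qquad\|\nabla\omega_r\|^2=N(N+1)+X^2 .
\end{equation}
Fix $\alpha>0$ and put $e=N-\alpha$. Minimality gives $\W(\omega_r)=e$, while $F(\omega_r)=\bar\alpha e+e^2+X^2$. So $\E^2=(X^2+e^2)/\bar\alpha$, where $\E=\E(\omega_r)$. By Theorem \ref{thm:C},
$$\bar\alpha|e|\leq\Theta(\E)+\bar\alpha\E^2 .$$
The right-hand side is $o(\E)$. Hence there are $\delta>0$ and a gauge $\Theta_1$, depending only on $\alpha,Q,m$, such that
\begin{equation}\label{E:final}
|e|\leq\min\{X,\Theta_1(X)\}\qquad\text{whenever }|e|\leq\delta\text{ and }X\leq\delta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\alpha=\lim_{r\downarrow0}N(r)$. It is positive, since $u$ is H\"older and vanishes at $0$. Use the variable $t=-\log r$, restricted to a half-line on which $e\leq\delta$. By \eqref{E:almgren}, $e(t)=2\int_t^\infty X^2$.

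For $2^{-j}\leq\delta$, let $S_j$ be the set where $2^{-j-1}<X\leq2^{-j}$. Applying \eqref{E:final} at times in $S_j$ approaching its essential infimum gives $\int_{S_j}X^2\leq\Theta_1(2^{-j})$. So
$$\int_{S_j}X\,dt\leq2^{j+1}\Theta_1(2^{-j}),$$
which is summable over large $j$. On the set where $X$ exceeds a fixed positive number, $X$ is integrable because $X^2$ is. As $e\leq X$, we conclude that $\int^\infty(X+e)\,dt<\infty$.

Thus $\omega_r$ converges in $L^2(S^2)$, and by \eqref{E:almgren}, $r^{-\alpha}\|\phi_r\|$ converges to a positive limit. So $r^{-\alpha}u(r\,\cdot)$ converges in $L^2_{\rm loc}$ to a non-zero map which is homogeneous of degree $\alpha$. By (Q2) the convergence is locally uniform and the limit is a minimiser.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
A homogeneous minimiser has $X=0$. By \eqref{E:final}, no degree lies within $\delta$ of a given $\alpha>0$, except possibly $\alpha$ itself. Positive degrees are bounded below by the H\"older exponent in (Q2). This proves (i). For (ii), repeat the proof of Theorem \ref{thm:A} with $t=\log r$ and $|e(t)|=2\int_t^\infty X^2$.
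\end{proof}

\section{Concluding Remarks and Further Questions}

The gauge in Theorem \ref{thm:C} comes from o-minimality and is not explicit. In particular, we do not obtain the power rate which \cite{KW} provides at almost every branch point.

\begin{enumerate}
\item[(1)] Can one take $\Theta(\sigma)=C\sigma^{1+\eta}$ for small $\sigma$, for some $\eta>0$? Are there minimisers for which the convergence in Theorem \ref{thm:A} is slower than every power of $r$?
\end{enumerate}

Our proof uses throughout that the cross-section is a surface, so that its branch sets form finite-dimensional families.

\begin{enumerate}
\item[(2)] Do Theorems \ref{thm:A} and \ref{thm:B} hold on domains of dimension at least four?
\end{enumerate}

\end{document}
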